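\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\PE}{\tilde{\mathbb{E}}}
\newcommand{\bad}{\mathrm{bad}}
\newcommand{\bv}{\mathbf{v}}
\renewcommand{\epsilon}{\varepsilon}

\title{Unconditional Lower Bounds for the\\ Submodular Santa Claus Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Santa Claus problem, indivisible resources are divided among players with the goal of making the smallest value of a player as large as possible. For monotone submodular valuations, Bamas, Morell, and Rohwedder [SODA'25] obtained an $n^{\epsilon}$-approximation in time $n^{O(1/\epsilon)}$ and a polylogarithmic approximation in quasi-polynomial time. The lower bounds in the literature exclude only small constant factors.

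We prove, without any complexity assumption, that running times of this form are unavoidable. An $n^{\epsilon}$-approximation needs $n^{\Omega(1/\sqrt{\epsilon})}$ queries, and a polylogarithmic approximation needs $n^{\Omega(\sqrt{\log n}/\log\log n)}$ queries. These are bounds on two-party communication, so they cover demand queries as well as value queries. They hold already for weighted matroid rank functions.

The same construction limits convex relaxations in the additive case. After $\tilde\Omega(1/\sqrt\epsilon)$ levels of the Sum-of-Squares hierarchy, the configuration LP still has integrality gap $n^{\epsilon}$ for the Santa Claus problem and $2-n^{-\epsilon}$ for makespan minimization on unrelated machines.
\end{abstract}

\section{Introduction}
An allocation is commonly judged by the sum, the product, or the minimum of the values of the players. For submodular valuations, polynomially many queries suffice to approximate utilitarian welfare~\cite{Von08} and Nash social welfare~\cite{LV21} within a constant factor. In this paper we show that the minimum is different: polynomially many queries do not even give a factor of $n^{o(1)}$.

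\paragraph{Problem setting.}
An instance of the Submodular Santa Claus problem consists of players $P$, resources $R$, and monotone submodular functions $f_p:2^R\to\mathbb R_{\ge0}$ with $f_p(\emptyset)=0$ for $p\in P$. We look for disjoint sets $S_p\subseteq R$ that maximize
\[
  \min_{p\in P} f_p(S_p).
\]
We write $\OPT$ for the optimum and call $|P|+|R|$ the size of the instance. Throughout, $n$ is an upper bound on the size, and logarithms are binary. A \emph{value query} returns $f_p(S)$ for given $p$ and $S$. A \emph{demand query} specifies a player and prices for the resources, and returns a set that maximizes value minus price.

For additive functions, Chakrabarty, Chuzhoy, and Khanna~\cite{CCK09} gave an $n^\epsilon$-approximation in time $n^{O(1/\epsilon)}$ and a polylogarithmic approximation in time $n^{O(\log n/\log\log n)}$. Bamas, Morell, and Rohwedder~\cite{BMR25} extended both results to submodular functions with value queries, improving on~\cite{GHIM09}. On the negative side, a factor below $2$ is NP-hard in the additive case~\cite{BD05}. For submodular functions, exponential communication is needed to solve the problem exactly~\cite{PR19}, and small constant factors are hard with oracle access~\cite{DV12}. Polynomial lower bounds on the ratio are known for the larger class of XOS functions, with value queries~\cite{BBKS20} and with demand queries~\cite{CFHLZ26}. The hard functions there are maxima of additive functions and are far from submodular. These works leave open whether polynomially many queries give a polylogarithmic, or even constant, approximation in the submodular case.

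We study this question in the two-party communication model. The players are split between Alice and Bob, and each of the two knows the functions of their own players. They share random bits and have unlimited computational power. A protocol must be correct with probability at least $2/3$, and we count the bits exchanged.

\paragraph{Contribution and outline.}
A \emph{weighted matroid rank function} maps a set to the largest weight of an independent subset, for some matroid with non-negative weights. Such functions are monotone and submodular, and utilitarian welfare can be maximized exactly for them by matroid intersection.

\begin{theorem}\label{thm:main}
There is a constant $\epsilon_0>0$ such that the following holds for all large $n$ and all $\epsilon$ with $\log\log n/\log n\le\epsilon\le\epsilon_0$. Distinguishing $\OPT\ge1$ from $\OPT<n^{-\epsilon}$ in the Submodular Santa Claus problem requires
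\[
  n^{\Omega\left(1/\sqrt{\epsilon\log(1/\epsilon)}\right)}
\]
bits of communication, even if all valuations are weighted matroid rank functions. If $n$ is large enough in terms of $\epsilon$, the bound improves to $n^{\Omega(1/\sqrt\epsilon)}$. The same bounds hold for the number of value and demand queries of a randomized $n^\epsilon$-approximation algorithm.
\end{theorem}

The hidden constants are absolute. In particular, there is no $n^{o(1)}$-approximation in polynomial time with oracle access, and a polylogarithmic approximation takes time $n^{\Omega(\sqrt{\log n}/\log\log n)}$. Together with~\cite{BMR25}, the complexity of an $n^\epsilon$-approximation is $n^{(1/\epsilon)^{\Theta(1)}}$. We do not determine the exact power of $1/\epsilon$, which lies between $1/2$ and $1$.

For additive functions there can be no such theorem, since all values can simply be read. Here our construction gives integrality gaps instead. It also applies to makespan minimization on unrelated machines, for which Lenstra, Shmoys, and Tardos~\cite{LST90} gave a $2$-approximation. The relaxations are defined in Section~\ref{sec:sos}.

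\begin{theorem}\label{thm:sos}
For $n$ and $\epsilon$ as in Theorem~\ref{thm:main}, the configuration LP with target value $1$ remains feasible after $\Omega(1/\sqrt{\epsilon\log(1/\epsilon)})$ levels of the Sum-of-Squares hierarchy on
\begin{enumerate}
\item an additive Santa Claus instance of size at most $n$ with optimum less than $n^{-\epsilon}$, and
\item an instance with at most $n$ jobs and unrelated machines whose optimal makespan exceeds $2-n^{-\epsilon}$.
\end{enumerate}
\end{theorem}

Thus $\Omega(\sqrt{\log n}/\log\log n)$ levels are needed to reach a polylogarithmic gap for Santa Claus, or any constant below $2$ for makespan.

Both theorems come from one construction. It forces every approximate solution to commit to a sequence $(v_1,\dots,v_h)$ of $h$ options, each one out of $n^{\Omega(1)}$. A solution will be a tree in a graph of polynomial size, so no vertex can record the whole sequence. Instead, each option is recorded by a \emph{set of siblings}, each of which carries a short fragment of it. Further down, their descendants have to guess the option again. Correct guesses lead to disjoint sets of resources, whereas wrong guesses lead almost always into one small set. Hence most guesses must be correct. The proof has three steps:
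\begin{enumerate}
\item Building an arborescence instance that stores $h$ options, runs a \emph{test} on them, and retrieves them (Section~\ref{sec:reduction}).
\item Constructing the fragments, which we call \emph{partition systems} (Section~\ref{sec:systems}).
\item Choosing the test: one for set disjointness (Section~\ref{sec:test}) and one for random linear equations (Section~\ref{sec:sos}).
\end{enumerate}

\paragraph{Further related work.}
The closest earlier work is by Bamas~\cite{Bam25}. Building on a gap instance of Li and Laekhanukit for Directed Steiner Tree~\cite{LL22}, he constructed arborescence instances on which a polynomial gap survives one round of the Sherali--Adams hierarchy. He proved a gap of $n^{\Omega(1/\ell)}$ after $\Omega(\ell)$ rounds of a weaker hierarchy and conjectured the same for Sherali--Adams. Theorem~\ref{thm:sos} gives such a gap after $\tilde\Omega(\sqrt\ell)$ levels of Sum-of-Squares, on different instances. In both papers, unrelated choices of siblings collide further down in the graph, and our partition systems use the same effect. The paper~\cite{Bam25} also contains a gap, due to Rohwedder, for polynomially many Sherali--Adams rounds on the assignment LP. It uses restricted assignment instances, where the configuration LP has constant gap. In general, the configuration LP itself has gap $\Omega(\sqrt{|P|})$ for Santa Claus~\cite{BS06} and gap $2$ for makespan~\cite{VW14}.

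We use several known ideas. The connection between Santa Claus and arborescences goes back to~\cite{BCG09,CCK09}, and a reduction from Santa Claus to makespan is given in~\cite{BLMRS24}. Communication lower bounds for allocation problems were developed by Nisan and Segal~\cite{NS06}. Our matroids are those of Balcan and Harvey~\cite{BH11}. Splitting a witness into $h$ blocks and checking it through an error-correcting code is familiar from parameterized inapproximability~\cite{KLM19}. The pseudo-expectation in Section~\ref{sec:sos} follows Grigoriev~\cite{Gri01} and Schoenebeck~\cite{Sch08}.

\section{Lower bound framework}
This section defines the arborescence problem, tests, and partition systems. It also derives Theorem~\ref{thm:main} from two statements that are proved later.

\subsection{The arborescence problem}
An instance is a layered directed graph in which every edge leads to the next layer. The first layer consists of the \emph{root}, and the vertices of the last layer are the \emph{sinks}. Every non-sink vertex $u$ has a normalized monotone submodular function $f_u$ on its set $\Gamma(u)$ of out-neighbors. For $\alpha\ge1$, an \emph{$\alpha$-solution} is an arborescence $T$ at the root in which every non-sink vertex $u$ satisfies
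\[
  f_u(\text{children of $u$ in $T$})\ge1/\alpha .
\]
Two additive types of vertices will be used. A \emph{choice vertex} has $f_u(S)=|S|$, so it needs one child. A \emph{branching vertex} has positive weights on $\Gamma(u)$ that sum to $1$, and $f_u(S)$ is the weight of $S$.

The associated Santa Claus instance has a player for each non-sink vertex and a resource for each vertex other than the root. Player $u$ values a set $S$ at
\[
  f_u(S\cap\Gamma(u))+|S\cap\{u\}| .
\]
If $f_u$ is additive, or a weighted matroid rank function, then so is this valuation.

\begin{lemma}\label{lem:santa}
The Santa Claus instance has $\OPT\ge1/\alpha$ if and only if there is an $\alpha$-solution.
\end{lemma}
\begin{proof}
Given an $\alpha$-solution $T$, each player in $T$ receives its children, and every other player $u$ receives resource $u$. Conversely, take an allocation of value at least $1/\alpha$. Starting from the root, let the children of $u$ be the resources in $\Gamma(u)$ that player $u$ holds. This gives an arborescence, because no resource has two holders. No player $u$ in it holds resource $u$, so its whole value comes from its children.
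\end{proof}

\subsection{Tests}
From now on we fix $n\ge2^{16}$ and a power of two $\alpha$ with $\log n\le\alpha\le n$. We write
\[
  \epsilon=\frac{\log\alpha}{\log n},\qquad \kappa=\Bigl\lfloor\frac{\log n}{4}\Bigr\rfloor,\qquad V=\F_2^\kappa .
\]
Note that $\alpha\ge16$ and $n^{1/5}\le|V|\le n^{1/4}$. It suffices to prove Theorems~\ref{thm:main} and~\ref{thm:sos} for such $\epsilon$, since rounding $n^\epsilon$ up to a power of two at most doubles $\epsilon$. The elements of $V$ are called \emph{options}.

A \emph{test} for $h$ options is an instance of the arborescence problem whose graph is a tree with all leaves at depth two. Its leaves are called \emph{challenges}. Each challenge $a$ comes with sets $V_1(a),\dots,V_h(a)\subseteq V$, and it \emph{accepts} $\bv=(v_1,\dots,v_h)\in V^h$ if $v_t\in V_t(a)$ for all $t$. We say that $\bv$ \emph{$\alpha$-passes} the test if the test has an $\alpha$-solution all of whose challenges accept $\bv$.

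The main technical result expresses, by a small instance, the statement that one of the $|V|^h$ sequences passes.

\begin{theorem}\label{thm:reduction}
Let $c=10^{-7}$ and let $h\ge1$ be an integer such that
\begin{itemize}
\item[(a)] $h^2\log(2/\epsilon)\le c/\epsilon$, or
\item[(b)] $h^2\le c/\epsilon$ and $n$ is large enough in terms of $h$.
\end{itemize}
For every test with at most $\alpha^{16h}$ challenges there is an arborescence instance with at most $\sqrt n$ vertices and the following properties.
\begin{enumerate}
\item If some $\bv\in V^h$ $1$-passes the test, then there is a $1$-solution.
\item If no $\bv\in V^h$ $\alpha$-passes the test, then there is no $\alpha$-solution.
\item The instance consists of copies of the test, choice vertices, branching vertices, and sinks. The functions of the test affect only their own copies.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:test}
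For all $h\ge1$ and $X_A,X_B\subseteq V^h$ there is a test with at most $\alpha^{16h}$ challenges such that every $\bv\in X_A\cap X_B$ $1$-passes it and no other $\bv$ $\alpha$-passes it. Its functions are weighted matroid rank functions. The function at the root depends only on $X_A$, the other functions depend only on $X_B$, and the rest of the test depends on neither.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h$ be the largest integer that satisfies (a), or (b) for the improved bound. By making $\epsilon_0$ small we may assume that $h$ exceeds any fixed constant. Suppose Alice holds $X_A\subseteq V^h$ and Bob holds $X_B\subseteq V^h$. Apply Theorem~\ref{thm:test}, Theorem~\ref{thm:reduction}, and Lemma~\ref{lem:santa}. This yields a Santa Claus instance of size at most $2\sqrt n\le n$ in which every valuation is known to Alice or to Bob. If $X_A$ and $X_B$ intersect, then $\OPT\ge1$. Otherwise $\OPT<1/\alpha=n^{-\epsilon}$. Deciding whether two subsets of an $N$-element set are disjoint needs $\Omega(N)$ bits of randomized communication~\cite{KS92,Raz92}. Here $N=|V|^h\ge n^{h/5}$, which gives both communication bounds.

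Given an approximation algorithm, both parties run it with the same random bits. Each query is answered by the party who knows the valuation, using $O(n)$ bits. At the end they exchange two bits to check whether every player has value at least $1/\alpha$. So the algorithm makes $\Omega(n^{h/5-1})$ queries.
\end{proof}

\subsection{Definition of partition systems}
A \emph{partition system} consists of a finite set $Y$ of \emph{points}, a finite set $\Pi$ of \emph{patterns}, a subset $\Pi_\bad\subseteq\Pi$, and, for each option $v\in V$, a map $\pi_v:Y\to\Pi$ and a set $Z_v\subseteq Y$. Each option thus partitions $Y$ into \emph{cells} $C(v,\sigma)=\pi_v^{-1}(\sigma)$. We say that $v$ \emph{fits} $\sigma$ if this cell is non-empty. The system has \emph{error} $\zeta$ if the following hold.
\begin{itemize}
\item[(P1)] All non-empty cells with the same pattern $\sigma$ have the same size $\mu(\sigma)$.
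\item[(P2)] For all $v$ we have $|Z_v|\le\zeta|Y|$ and $|\pi_v^{-1}(\Pi_\bad)|\le\zeta|Y|$.
\item[(P3)] If distinct options $v,v'$ both fit $\sigma\notin\Pi_\bad$, then $|C(v',\sigma)\setminus Z_v|\le\zeta\mu(\sigma)$.
\end{itemize}
So the cells of $v$ cover all of $Y$. But if we keep a typical pattern of $v$ and switch to any other option, the new cell lies almost entirely in the small set $Z_v$.

\begin{lemma}\label{lem:systems}
For every integer $d\ge1$ there is a partition system with error $e^{-d/1250}$ and
\[
  |Y|,|\Pi|\le(2m+1)^d,\qquad\text{where } m=\lceil80(1+\kappa/d)\rceil .
\]
In this system, the options that fit a given pattern are the solutions of at most $d$ affine equations over $\F_2$. If $\lceil d/10\rceil!\ge|V|$, there is also a partition system with error $e^{-d/1250}$ and $|Y|,|\Pi|\le9^d$.
\end{lemma}

The point of the lemma is that there can be far more options than points and patterns. A vertex has room for only a constant number of options, but it has room for $h$ patterns.

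\section{Reduction to the arborescence problem}\label{sec:reduction}
In this section we prove Theorem~\ref{thm:reduction}. Fix a partition system with error $\zeta$ and a test with set of challenges $A$.

\subsection{Construction of the instance}
We name vertices by labels in square brackets. Vertices in different layers are always distinct. Below, the $\sigma_t$ range over $\Pi$, the $y_t$ over $Y$, and $a$ over $A$.

\paragraph{Storing.}
For $t=1,\dots,h$ there are two layers. The root is the empty label.
\begin{itemize}
\item The choice vertex $[\sigma_1,\dots,\sigma_{t-1}]$ has an edge to $[\sigma_1,\dots,\sigma_{t-1}\mid v]$ for every $v\in V$.
\item The branching vertex $[\sigma_1,\dots,\sigma_{t-1}\mid v]$ has an edge of weight $\mu(\sigma_t)/|Y|$ to $[\sigma_1,\dots,\sigma_t]$ for every $\sigma_t$ that $v$ fits.
\end{itemize}

\paragraph{Testing.}
Each vertex $[\sigma_1,\dots,\sigma_h]$ is the root of its own copy of the test. In this copy, challenge $a$ has the label $[a;\sigma_1,\dots,\sigma_h]$.

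\paragraph{Retrieving.}
For $t=1,\dots,h$ there are again two layers.
\begin{itemize}
\item The choice vertex $[a;y_1,\dots,y_{t-1},\sigma_t,\dots,\sigma_h]$ has an edge to $[a;y_1,\dots,y_{t-1},\sigma_t,\dots,\sigma_h\mid v]$ for every $v\in V_t(a)$ that fits $\sigma_t$.
\item The latter is a branching vertex. For every $y_t\in C(v,\sigma_t)$ it has an edge of weight $1/\mu(\sigma_t)$ to $[a;y_1,\dots,y_t,\sigma_{t+1},\dots,\sigma_h]$.
\end{itemize}
The sinks are the vertices $[a;y_1,\dots,y_h]$. There are $4h+3$ layers, and the number of possible labels is at most
\begin{equation}\label{eq:size}
  (4h+3)\cdot|A|\cdot\max\{|Y|,|\Pi|\}^h\cdot|V| .
\end{equation}

\subsection{From a passing sequence to a solution}
\begin{lemma}\label{lem:complete}
If $\bv\in V^h$ $1$-passes the test, then the instance has a $1$-solution $T(\bv)$.
\end{lemma}
\begin{proof}
We build $T(\bv)$ from the root. In step $t$ of both storing and retrieving, every choice vertex takes the option $v_t$, and every branching vertex takes all its out-neighbors. In each copy of the test that is reached, we use a $1$-solution whose challenges accept $\bv$. The edges needed for retrieving exist, because $v_t\in V_t(a)$ for these challenges and $v_t$ fits every pattern $\sigma_t$ that is reached.

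It remains to check that no vertex gets two parents. Only the vertices $[a;y_1,\dots,y_t,\sigma_{t+1},\dots,\sigma_h]$ with $t\ge1$ can have several in-neighbors. The parent of such a vertex must have option $v_t$ and pattern $\sigma_t=\pi_{v_t}(y_t)$, and this determines it.
\end{proof}

\subsection{From an approximate solution to a passing sequence}
An approximate solution may pick different options in different branches, and it may keep only a $1/\alpha$ fraction of the weight at each branching vertex. We deal with both by following a random path.

\begin{lemma}\label{lem:sound}
Suppose that $h\zeta(\alpha^{2h}|A|+2\alpha)<1$. If no $\bv\in V^h$ $\alpha$-passes the test, then the instance has no $\alpha$-solution.
\end{lemma}
\begin{proof}
Assume that $T$ is an $\alpha$-solution. We walk in $T$ from the root to a sink. During storing and retrieving, the walk moves from a choice vertex to a fixed child, and from a branching vertex to a random child with probability proportional to its weight. The children have total weight at least $1/\alpha$. So each child is taken with probability at most $\alpha$ times its weight.

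Let $v_1,\sigma_1,\dots,v_h,\sigma_h$ be the options and patterns seen during storing. The walk then enters a copy of the test, and $T$ contains an $\alpha$-solution of this copy. Since $(v_1,\dots,v_h)$ does not $\alpha$-pass, this solution has a challenge $a$ that does not accept $(v_1,\dots,v_h)$. The walk moves to a fixed such challenge. Let $v'_1,y_1,\dots,v'_h,y_h$ be the options and points seen afterwards.

We have $v'_t\in V_t(a)$ for all $t$, so $v'_t\ne v_t$ for some $t$. By taking the first such $t$, we see that one of the following events always occurs:
\begin{align*}
  E_t&:\quad v'_s=v_s\text{ for all }s<t,\text{ and }y_t\in Z_{v_t},\\
  F_t&:\quad v'_t\ne v_t\text{ and }y_t\notin Z_{v_t}.
\end{align*}

\emph{The events $F_t$.} By (P2), the patterns in $\Pi_\bad$ have weight at most $\zeta$ at the vertex where $\sigma_t$ is chosen. So $\sigma_t\in\Pi_\bad$ with probability at most $\alpha\zeta$. Now condition on the walk up to the choice of $v'_t$, and suppose that $\sigma_t\notin\Pi_\bad$ and $v'_t\ne v_t$. Both options fit $\sigma_t$. By (P3), the points outside $Z_{v_t}$ have weight at most $\zeta$ in the next step. Hence $\mathbb P[F_t]\le2\alpha\zeta$.

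\emph{The events $E_t$.} Condition on the walk up to the vertex $[\sigma_1,\dots,\sigma_{t-1}\mid v_t]$. Every continuation to a sink has probability at most
\[
  \prod_{s=t}^h\frac{\alpha\,\mu(\sigma_s)}{|Y|}\cdot\prod_{s=1}^h\frac{\alpha}{\mu(\sigma_s)}
  \;\le\;\frac{\alpha^{2h}}{|Y|^{h-t+1}\prod_{s<t}\mu(\sigma_s)} .
\]
Since $T$ is an arborescence, different continuations end in different sinks. If $E_t$ occurs, then the sink $[a;y_1,\dots,y_h]$ has $y_s\in C(v_s,\sigma_s)$ for $s<t$ and $y_t\in Z_{v_t}$. These sets are fixed by the conditioning. So the number of continuations in $E_t$ is at most
\[
  |A|\cdot\prod_{s<t}\mu(\sigma_s)\cdot\zeta|Y|\cdot|Y|^{h-t}.
\]
Multiplying the two bounds gives $\mathbb P[E_t]\le\alpha^{2h}|A|\zeta$.

Summing over $t$ we obtain $1\le h\zeta(\alpha^{2h}|A|+2\alpha)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
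We apply Lemma~\ref{lem:systems} with some $d\ge d_0=25000\,h\log\alpha$. Then $\zeta\le\alpha^{-20h}$, so
\[
  h\zeta(\alpha^{2h}|A|+2\alpha)\le2h\alpha^{-2h}<1 .
\]
The three properties follow from Lemmas~\ref{lem:complete} and~\ref{lem:sound} and from the construction. It remains to bound the size.

In case (a), take $d=d_0$ and the first system. Since $\kappa/d\le1/\epsilon$, we have $2m+1\le323/\epsilon\le(2/\epsilon)^9$. Therefore
\begin{equation}\label{eq:dh}
  dh\log(2m+1)\le225000\,h^2\log(2/\epsilon)\log\alpha\le\tfrac18\log n .
\end{equation}
In case (b), take $d=\lfloor\log n/(26h)\rfloor$. This is at least $d_0$ because $h^2\le c/\epsilon$. For fixed $h$, the logarithm of $\lceil d/10\rceil!$ has order $\log n\log\log n$. So the second system exists once $n$ is large enough, and $9^{dh}\le n^{1/8}$.

In both cases $(4h+3)|A|\le\alpha^{17h}\le n^{1/8}$. Hence \eqref{eq:size} is at most $n^{1/8}\cdot n^{1/8}\cdot n^{1/4}=\sqrt n$.
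\end{proof}

\section{Constructing partition systems}\label{sec:systems}
We now prove Lemma~\ref{lem:systems}. In both systems an option $v$ divides a point into $d$ \emph{positions} and declares each of them \emph{consistent} or not. The pattern $\pi_v(y)$ keeps the consistent positions of $y$ and overwrites the others by stars. We verify two properties.
\begin{itemize}
\item[(Q1)] For every $v$ and uniform $y\in Y$, the positions are consistent independently with probability $1/2$.
\item[(Q2)] Let $v\ne v'$ fit a pattern $\sigma$ with $s$ starred positions, and let $y\in C(v',\sigma)$ be uniform. Then the number of positions of $y$ that are consistent for $v$ is at least $d-s+W$. Here $W$ is a sum of at most $d$ independent $0/1$ variables with $\mathbb E[W]\ge(s-d/10)/4$.
\end{itemize}
The reason for (Q2) is that the unstarred positions are consistent for $v$ in any case, and a wrong option makes some starred positions consistent by accident.

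\paragraph{First system: tables.}
We encode each option $v$ as a table $M(v)\in\F_2^{d\times m}$ using a linear map $M$. We require that for $v\ne0$, at most $d/10$ rows of $M(v)$ have fewer than $m/4$ ones. To see that such a map exists, choose it uniformly at random. For $v\ne0$ the table $M(v)$ is uniform, and by Hoeffding's inequality a row has fewer than $m/4$ ones with probability at most $e^{-m/8}$. So the requirement fails with probability at most
\[
  2^\kappa\cdot2^d\cdot e^{-md/80}\le(2/e)^{\kappa+d}<1 .
\]
Let $Y=([m]\times\F_2)^d$ and $\Pi=(([m]\times\F_2)\cup\{*\})^d$. The positions are the $d$ coordinates. Position $i$ with entry $(j,b)$ is consistent for $v$ if $b=M(v)_{ij}$. An option fits a pattern exactly if all unstarred entries are consistent for it, and these are at most $d$ affine equations. A non-empty cell with $s$ stars has $m^s$ points. So (P1) holds, and (Q1) is clear.

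For (Q2), a starred position $i$ of $y$ has the entry $(j,1+M(v')_{ij})$, where $j$ is uniform and independent of the other positions. It is consistent for $v$ exactly if $M(v+v')_{ij}=1$. This has probability at least $1/4$ for all but at most $d/10$ positions.

\paragraph{Second system: matchings.}
We encode the options as perfect matchings on $[2d]$, any two of which share at most $d/10$ edges. Let $j=\lceil d/10\rceil$. A uniform perfect matching shares $j$ or more edges with a given one with probability at most
\[
  \binom dj\frac{1}{(2d-1)(2d-3)\cdots(2d-2j+1)}\le\frac1{j!}.
\]
So a greedy choice yields at least $j!\ge|V|$ suitable matchings.

Let $Y=\{0,1\}^{2d}$ and $\Pi=\{0,1,*\}^{2d}$. The positions of an option are the $d$ edges of its matching. An edge is consistent if $y$ has equal bits at its ends, and otherwise both ends are overwritten by stars. A non-empty cell with $s$ starred edges has $2^s$ points. So (P1) holds, and (Q1) is again clear.

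For (Q2), both $v$ and $v'$ match the $2s$ starred coordinates among themselves. Apart from at most $d/10$ common edges, these two matchings form alternating cycles. A uniform $y\in C(v',\sigma)$ is given by one independent fair bit for each starred edge of $v'$, which says at which end the $1$ is. Consider a cycle with $k\ge2$ edges of each matching, and let $z_1,\dots,z_k$ be its bits in cyclic order. The edge of $v$ between the $i$-th and the next edge of $v'$ is consistent exactly if $z_i+z_{i+1}$ has a prescribed parity. For $i=1,\dots,k-1$ these events are independent and have probability $1/2$. Since $k-1\ge k/2$, all cycles together give at least $(s-d/10)/2$ independent fair coins.

\begin{proof}[Proof of Lemma~\ref{lem:systems}]
In either system, let $Z_v$ be the set of points with at least $0.55d$ consistent positions for $v$. Let $\Pi_\bad$ be the set of patterns with more than $0.52d$ starred positions. By (Q1) and Hoeffding's inequality, both sets in (P2) have density at most $e^{-2(0.02)^2d}=e^{-d/1250}$.

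For (P3) we have $s\le0.52d$, so
\[
  d-s+\mathbb E[W]\ge d-\tfrac34s-\tfrac1{40}d\ge0.585d .
\]
By (Q2), $y\notin Z_v$ implies $W<\mathbb E[W]-0.035d$. This has probability at most $e^{-2(0.035)^2d}\le e^{-d/1250}$.
\end{proof}

\section{A test for set disjointness}\label{sec:test}
A single matroid can record an arbitrary subfamily of a large family of nearly disjoint sets. The next lemma is a special case of the construction of Balcan and Harvey~\cite{BH11}. Appendix~\ref{app:matroid} contains a short proof.

\begin{lemma}\label{lem:matroid}
Let $\beta\ge2$ be an integer that divides $K$. Let $\mathcal B$ be a family of $K$-element subsets of a finite set $U$, any two of which share at most $K/(4\beta^2)$ elements. For every $\mathcal X\subseteq\mathcal B$ there is a matroid on $U$ in which the sets in $\mathcal X$ have rank $K$ and the sets in $\mathcal B\setminus\mathcal X$ have rank at most $K/\beta$.
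\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Let $\beta=2\alpha$ and $Q=16\alpha^3\le\alpha^4$, and note that $Q$ is a power of two. Read an option $v\in\F_2^\kappa$ as the coefficient vector of a polynomial over $\F_Q$, and let $H(v)\subseteq\F_Q^2$ be the graph of this polynomial. Each graph has $Q$ elements, and two of them share fewer than $\kappa\le\alpha$. Put
\[
  U=(\F_Q^2)^h,\qquad K=Q^h,\qquad B(\bv)=H(v_1)\times\dots\times H(v_h).
\]
The sets $B(\bv)$ have size $K$, and two of them share at most $K\alpha/Q=K/(4\beta^2)$ elements. Let $\rho_A$ and $\rho_B$ be the rank functions from Lemma~\ref{lem:matroid} for the subfamilies indexed by $X_A$ and $X_B$.

The root of the test has one child for each $u\in U$, and its function is $\rho_A/K$. Each child $u$ has one child $(u,u')$ for each $u'\in U$, and its function is $\rho_B/K$. There are $Q^{4h}\le\alpha^{16h}$ challenges. We set
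\[
  V_t(u,u')=\{v\in V: u_t,u'_t\in H(v)\},
\]
so that $(u,u')$ accepts $\bv$ exactly if $u,u'\in B(\bv)$.

If $\bv\in X_A\cap X_B$, then taking the set $B(\bv)$ at both levels shows that $\bv$ $1$-passes. Conversely, consider an $\alpha$-solution whose challenges accept $\bv$. Each of its inner vertices has a child, so every set of children in it corresponds to a subset of $B(\bv)$. Hence $\rho_A(B(\bv))$ and $\rho_B(B(\bv))$ are both at least $K/\alpha>K/\beta$, which means that $\bv\in X_A\cap X_B$.
\end{proof}

\section{Integrality gaps for the Sum-of-Squares hierarchy}\label{sec:sos}
This section proves Theorem~\ref{thm:sos}.

\paragraph{The relaxations.}
For Santa Claus, the \emph{configuration LP} with target $1$ has a variable $x_{p,S}\ge0$ for every player $p$ and set $S$ with $f_p(S)\ge1$. The variables of each player sum to $1$, and the variables whose set contains a given resource sum to at most $1$. In makespan minimization, every job has a size on each machine, possibly infinite, and we assign the jobs so as to minimize the largest load. Here the LP has a variable $x_{i,S}\ge0$ for every machine $i$ and set $S$ of jobs with load at most $1$ on $i$. The variables of each machine sum to $1$, and so do the variables whose set contains a given job.

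Write all constraints in the form $e\ge0$, with two inequalities for each equation. The LP is \emph{feasible after $\ell$ levels of Sum-of-Squares} if there is a linear functional $\PE$ on polynomials of degree at most $2\ell+1$ that respects the identities $x^2=x$ and satisfies
\[
  \PE[1]=1,\qquad\PE[q^2]\ge0,\qquad\PE[q^2e]\ge0
\]
for all constraints $e$ and all polynomials $q$ of degree at most $\ell$.

\subsection{A test for random equations}
Let $h$ be the largest integer that satisfies condition (a) of Theorem~\ref{thm:reduction}. We may assume $h\ge48$. Set
\[
  \ell=\lfloor h/24\rfloor-1,\qquad D=2\ell+2\le h/12,\qquad k=\alpha^4,\qquad d'=\log(2\alpha).
\]
For $i\in[k]$ choose matrices $L_{i,1},\dots,L_{i,h}\in\F_2^{d'\times\kappa}$ and a vector $b_i\in\F_2^{d'}$, all uniformly and independently. Equation $i$ is
\[
  L_{i,1}v_1+\dots+L_{i,h}v_h=b_i .
\]
The root of the test is a branching vertex with a child of weight $1/k$ for each equation. Child $i$ is a choice vertex. Its children are the challenges $a=(i,z_1,\dots,z_h)$ with $z_t\in\F_2^{d'}$ and $z_1+\dots+z_h=b_i$. We set $V_t(a)=\{v:L_{i,t}v=z_t\}$ and call $i$ the \emph{index} of $a$. Let $G$ be the instance that Section~\ref{sec:reduction} builds from this test and the first partition system.

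We also consider the larger test in which all tuples $(z_1,\dots,z_h)$ are allowed. It has $k(2\alpha)^h\le\alpha^{16h}$ challenges. Let $G^+$ be the instance built from it. A vertex of $G^+$ is \emph{illegal} if its label contains a challenge with $z_1+\dots+z_h\ne b_i$. Deleting the illegal vertices from $G^+$ gives $G$.

Every $\bv$ $1$-passes the larger test, in exactly one way. So Lemma~\ref{lem:complete} gives a $1$-solution $T(\bv)$ of $G^+$. For a vertex $u$ of $G^+$, let $g_u(\bv)=1$ if $u\in T(\bv)$ and $g_u(\bv)=0$ otherwise. By construction, $u\in T(\bv)$ exactly if
\begin{itemize}
\item $v_t$ fits $\sigma_t$ for every pattern $\sigma_t$ in the label of $u$,
\item the option in the label, if there is one, equals $v_t$ for the current step $t$, and
\item the challenge in the label, if there is one, satisfies $L_{i,t}v_t=z_t$ for all $t$.
\end{itemize}
A point $y_t$ in the label imposes no condition, since the cells of $v_t$ cover $Y$. These conditions prescribe the values of at most $hd+\kappa+hd'$ linear forms in $\bv\in\F_2^{h\kappa}$, which we call the \emph{forms of $u$}. By \eqref{eq:dh} and $\alpha^{17h}\le n^{1/8}$, their number is at most $\frac12\log n$.

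For $\lambda=(\lambda_1,\dots,\lambda_k)$ with $\lambda_i\in\F_2^{d'}$, let $|\lambda|$ be the number of $i$ with $\lambda_i\ne0$. Define
\[
  L_\lambda(\bv)=\sum_{i,t}\lambda_i^\top L_{i,t}v_t,\qquad b_\lambda=\sum_i\lambda_i^\top b_i .
\]

\begin{lemma}\label{lem:random}
The equations can be chosen so that both of the following hold.
\begin{enumerate}
\item Every $\bv$ satisfies fewer than $k/\alpha$ equations.
\item Suppose that $|\lambda|\le2D$ and that $L_\lambda$ lies in the span of the forms of $u_1,\dots,u_D$. Then every $i$ with $\lambda_i\ne0$ is the index of a challenge in the label of one of $u_1,\dots,u_D$. In particular, $|\lambda|\le D$.
\end{enumerate}
\end{lemma}
\begin{proof}
A fixed $\bv$ satisfies the equations independently with probability $1/(2\alpha)$ each. By a Chernoff bound, it satisfies at least $k/\alpha$ of them with probability at most $e^{-\alpha^3/6}$. There are $2^{h\kappa}\le2^{\alpha^2}$ sequences and $\alpha\ge16$. So the first claim fails with probability less than $1/2$.

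For the second claim, fix $\lambda$, fix $D$ possible labels, and fix the coefficients of a linear combination of their forms. Suppose $\lambda_i\ne0$ for an index $i$ that occurs in none of the labels. The contribution of $i$ to $L_\lambda$ is a uniform linear form, independent of all other terms. So $L_\lambda$ equals the combination with probability $2^{-h\kappa}\le n^{-h/5}$. There are at most $(2\alpha k)^{2D}\le n^D$ choices of $\lambda$, and at most $(\sqrt n\cdot\sqrt n)^D$ choices of labels and coefficients. The failure probability is thus at most $n^{2D-h/5}\le n^{-h/30}<1/2$.
\end{proof}

Fix such equations. A challenge of the smaller test with index $i$ accepts only solutions of equation $i$. By the first claim, no $\bv$ $\alpha$-passes this test. Hence \emph{$G$ has no $\alpha$-solution.}

\subsection{The pseudo-expectation}
For a linear form $S$ on $\F_2^{h\kappa}$ let $\chi_S(\bv)=(-1)^{S(\bv)}$. These characters are a basis of the real functions of $\bv$. Define a linear functional by
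\[
  \PE[\chi_S]=\begin{cases}(-1)^{b_\lambda}&\text{if $S=L_\lambda$ for some $\lambda$ with $|\lambda|\le D$,}\\0&\text{otherwise.}\end{cases}
\]
This is well defined. Indeed, if $L_\lambda=L_\nu$ and $|\lambda|,|\nu|\le D$, then $L_{\lambda+\nu}=0$. Lemma~\ref{lem:random}, applied to $D$ copies of the root, gives $\lambda=\nu$. Clearly $\PE[1]=1$.

\begin{lemma}\label{lem:pe}
If $q$ is a polynomial of degree at most $D/2$ in the functions $g_u$, then $\PE[q^2]\ge0$. If $g$ is a product of at most $D$ functions $g_u$, one of which belongs to an illegal vertex, then $\PE[g]=0$.
\end{lemma}
\begin{proof}
A product of functions $g_u$ depends only on the forms of the vertices involved. So its Fourier expansion uses only forms in their span.

Write $q=\sum_S\hat q_S\chi_S$, where each $S$ lies in the span of the forms of $D/2$ vertices. Call two such forms $S,S'$ equivalent if $S+S'=L_\lambda$ with $|\lambda|\le D$. If also $S'+S''=L_\nu$ with $|\nu|\le D$, then $S+S''=L_{\lambda+\nu}$ lies in the span of the forms of $D$ vertices. Lemma~\ref{lem:random} gives $|\lambda+\nu|\le D$. So the relation is transitive, and within a class $\PE[\chi_{S+S''}]=\PE[\chi_{S+S'}]\,\PE[\chi_{S'+S''}]$. Choosing a representative $S_{\mathcal C}$ of each class $\mathcal C$, we get
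\[
  \PE[q^2]=\sum_{\mathcal C}\Bigl(\sum_{S\in\mathcal C}\hat q_S\,\PE[\chi_{S+S_{\mathcal C}}]\Bigr)^2\ge0 .
\]

For the second claim, let $(i,z_1,\dots,z_h)$ be the challenge of the illegal vertex and let $z=z_1+\dots+z_h\ne b_i$. Choose $\nu$ supported on $\{i\}$ with $\nu_i^\top(z+b_i)=1$. Whenever $g(\bv)\ne0$ we have $L_\nu(\bv)=\nu_i^\top z$. Therefore
\[
  g=(-1)^{\nu_i^\top z}\,\chi_{L_\nu}\,g .
\]
Let $\mathcal S$ be the span of the forms of the factors of $g$, and let $I$ be the set of indices in their labels. Then $L_\nu\in\mathcal S$, $i\in I$, and $|I|\le D$. By Lemma~\ref{lem:random}, a form $S\in\mathcal S$ has $\PE[\chi_S]\ne0$ exactly if $S=L_\lambda$ for some $\lambda$ supported in $I$. This property is unchanged by adding $L_\nu$. So $\PE[\chi_{L_\nu}\chi_S]=(-1)^{\nu_i^\top b_i}\,\PE[\chi_S]$ for all $S\in\mathcal S$. It follows that $\PE[g]=(-1)^{\nu_i^\top(z+b_i)}\,\PE[g]=-\PE[g]$.
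\end{proof}

\subsection{The two gap instances}
\begin{proof}[Proof of Theorem~\ref{thm:sos}]
Every non-sink vertex of $G$ is a choice vertex or a branching vertex. So the Santa Claus instance of $G$ is additive, and $\OPT<1/\alpha$ by Lemma~\ref{lem:santa}.

The scheduling instance of $G$ has a machine for each vertex other than the root. Its jobs are as follows, where all sizes not mentioned are infinite.
\begin{itemize}
\item A choice vertex $u$ owns one job. It has size $1$ on every machine in $\Gamma(u)$, and also on $u$ unless $u$ is the root.
\item A branching vertex $u$ owns one job for each edge $(u,w)$. Its size is the weight of the edge on machine $u$, and $1$ on machine $w$.
\end{itemize}
Since $G$ has at most $\sqrt n$ vertices, there are at most $n$ jobs and machines in total. Suppose that some schedule has makespan at most $2-1/\alpha$. Starting from the root, let the children of $u$ be the out-neighbors that process a job owned by $u$. No machine has two jobs of size $1$, so this gives an arborescence. Each of its vertices other than the root processes a job of size $1$ from its parent, and so keeps own jobs of total size at most $1-1/\alpha$. The root cannot keep its job. Hence we have an $\alpha$-solution of $G$, which is impossible. The optimal makespan therefore exceeds $2-1/\alpha$.

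We now show feasibility, for both problems at once. Consider first the instances built in the same way from $G^+$. Every $\bv$ gives an integral solution of their configuration LPs. In the Santa Claus instance, players in $T(\bv)$ receive their children and all other players receive their own resource. In the scheduling instance, vertices in $T(\bv)$ send their jobs to their children and all other vertices keep their jobs.

An edge $(u,w)$ lies in $T(\bv)$ with indicator $g_u$ if $u$ is a branching vertex. If $u$ is a choice vertex, the indicator is $g_w$, because $u$ is the only in-neighbor of $w$. So, as a function of $\bv$, every LP variable equals $0$, $g_u$, or $1-g_u$ for some vertex $u$. The same is true for the slack of every constraint. Indeed, all player, machine, and job constraints are tight, and so are the resource constraints except for a sink $w$, where the slack is $1-g_w$.

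Substitute these functions for the variables of the LP of $G$ and apply $\PE$. The functions take values in $\{0,1\}$, so the identities $x^2=x$ are respected. Each constraint for $G$ arises from the corresponding one for $G^+$ by omitting terms that are zero or equal to $g_w$ with $w$ illegal. After the substitution, its slack is therefore $e=e_0+e_1$. Here $e_0$ is of the form $0$, $g_u$, or $1-g_u$, and $e_1$ is a linear combination of functions $g_w$ with $w$ illegal. Let $q$ have degree at most $\ell$. Since $e_0^2=e_0$ and $\ell+1=D/2$, Lemma~\ref{lem:pe} gives $\PE[q^2]\ge0$ and
\[
  \PE[q^2e]=\PE[(qe_0)^2]+\PE[q^2e_1]=\PE[(qe_0)^2]\ge0 .
\]
Both LPs are thus feasible after $\ell=\Omega(1/\sqrt{\epsilon\log(1/\epsilon)})$ levels.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:matroid}}\label{app:matroid}
\begin{proof}
Let $b=K/\beta$. For $J\subseteq\mathcal B\setminus\mathcal X$ let $B(J)$ be the union of the sets in $J$. For $S\subseteq U$ define
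\[
  \psi(S,J)=|S\cup B(J)|-(K-b)|J|,\qquad
  \rho(S)=\min\Bigl\{K,\ \min_{|J|\le2\beta}\psi(S,J)\Bigr\}.
\]
If $|J|\le4\beta$, the bound on the pairwise intersections gives
\begin{equation}\label{eq:psi}
  \psi(S,J)\ge\psi(\emptyset,J)\ge b|J|-\binom{|J|}{2}\frac{K}{4\beta^2}\ge\frac{b|J|}{2}.
\end{equation}
So $\rho$ is integer-valued and monotone, and $0\le\rho(S)\le\psi(S,\emptyset)=|S|$. It is a matroid rank function once we show that
\[
  \rho(S)+\rho(S')\ge\rho(S\cup S')+\rho(S\cap S').
\]
If $\rho(S)=K$ or $\rho(S')=K$, this follows from $\rho\le K$ and monotonicity. Otherwise, let $J$ and $J'$ attain the minima for $S$ and $S'$. The intersection of $S\cup B(J)$ and $S'\cup B(J')$ contains $(S\cap S')\cup B(J\cap J')$. Hence
\[
  \rho(S)+\rho(S')\ge\psi(S\cup S',J\cup J')+\psi(S\cap S',J\cap J').
\]
The second term is at least $\rho(S\cap S')$. The first term is at least $\rho(S\cup S')$ if $|J\cup J'|\le2\beta$. Otherwise $2\beta<|J\cup J'|\le4\beta$, and by \eqref{eq:psi} it is at least $\beta b=K\ge\rho(S\cup S')$.

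Finally, a set $B\in\mathcal B\setminus\mathcal X$ has $\rho(B)\le\psi(B,\{B\})=b$. For $B\in\mathcal X$ and $|J|\le2\beta$, we have by \eqref{eq:psi} that
\[
  \psi(B,J)=\psi(\emptyset,J)+|B\setminus B(J)|\ge\frac{b|J|}{2}+K-\frac{K|J|}{4\beta^2}\ge K .
\]
So $\rho(B)=K$.
\end{proof}

\end{document}
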